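\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{propintro}[thmintro]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\Gamma}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\cu}{\subseteq}
\newcommand{\CAT}{{\rm CAT(0)}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\aut}{Aut}

\begin{document}

\title{Fixed subgroups in coarse median groups\\ and a Scott bound for right-angled Artin groups}
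\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen Fioravanti's finiteness theorem for fixed subgroups of coarse-median preserving automorphisms in two directions.

First, we dispense with the cubulation. In a group with an equivariant coarse median, of any rank, every subgroup that is an approximate median subalgebra is finitely generated and undistorted. This applies to fixed subgroups and equalisers.

Secondly, we prove an analogue of the Scott conjecture. In a right-angled Artin group on $n$ generators, the fixed subgroup of an arbitrary set of untwisted automorphisms has a classifying space whose number of cells is bounded in terms of $n$ alone. A similar bound on ranks holds for conjugating automorphisms of right-angled Coxeter groups. One ingredient is a short $\ell^2$--proof of the Scott conjecture for free groups and free products.
\end{abstract}

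\maketitle

\section{Introduction.}

Let $G$ be a finitely generated group and let $\Fix\Phi$ be the subgroup of elements fixed by a set $\Phi\cu\aut G$. We are concerned with two problems.

\begin{quest}\label{Q1}
Under what geometric assumptions is $\Fix\Phi$ finitely generated and undistorted?
\end{quest}

\begin{quest}\label{Q2}
When can the complexity of $\Fix\Phi$ be bounded independently of $\Phi$?
\end{quest}

For an automorphism of the free group $\F_n$, finite generation is due to Gersten \cite{Ger87}. Scott's conjecture that the rank is at most $n$ was proved by Bestvina and Handel \cite{BH92}. It was extended to sets of automorphisms by Dicks and Ventura \cite{DV96}, and to free products by Collins and Turner \cite{CT94}. In hyperbolic groups, fixed subgroups of automorphisms are quasi-convex \cite{Pau89,Neu92}, and they fall into finitely many isomorphism types, as they do in toral relatively hyperbolic groups \cite{GL15}.

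Beyond negative curvature, both problems require a restriction on $\Phi$. Fioravanti \cite{Fio24} proposed to consider automorphisms that preserve a coarse median $\mu$ up to bounded error. Their fixed subgroups are \emph{approximate median subalgebras}: subgroups $H$ such that $\mu(H\times H\times H)$ lies in a bounded neighbourhood of $H$. When $\mu$ comes from a proper cocompact action on a $\CAT$ cube complex, he showed that such subgroups are finitely generated, undistorted and cocompactly cubulated \cite[Theorems~B and~4.10]{Fio24}. He asked whether the first two conclusions hold in all coarse median groups of finite rank, noting that finite generation was unknown even in hierarchically hyperbolic groups \cite[Question~6]{Fio24}.

Our first result answers this for equivariant coarse medians, with no assumption on the rank. Here $\mu$ is \emph{equivariant} if the distance from $g\mu(a,b,c)$ to $\mu(ga,gb,gc)$ is bounded independently of $a,b,c,g\in G$. This holds for the usual coarse medians on hyperbolic, cocompactly cubulated and hierarchically hyperbolic groups.

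\begin{thmintro}\label{thmA}
Let $G$ be a finitely generated group with an equivariant coarse median. If a subgroup $H\leq G$ is an approximate median subalgebra, then:
\begin{enumerate}
\item $H$ is finitely generated and undistorted in $G$;
\item $H$ inherits an equivariant coarse median, of no larger rank. In particular, $H$ is finitely presented, with at most quadratic Dehn function.
\end{enumerate}
\end{thmintro}

\begin{corintro}\label{corB}
Let $G$ be as in Theorem~\ref{thmA}. The conclusions of the theorem hold for the fixed subgroup of any finite set of coarse-median preserving automorphisms of $G$. More generally, they hold for any finite intersection of equalisers of pairs of coarse-median preserving homomorphisms from $G$ to groups with a coarse median.
\end{corintro}

We turn to Question~\ref{Q2}. The coarse-median preserving automorphisms of a right-angled Artin group $\A_\G$ form the group $U(\A_\G)$ of \emph{untwisted} automorphisms \cite[Proposition~A]{Fio24}. Omitting graph automorphisms from its standard generators gives a finite-index subgroup $U_0(\A_\G)$. For the right-angled Coxeter group $\W_\G$, partial conjugations generate a finite-index subgroup $\aut_0\W_\G\leq\aut\W_\G$. For $\varphi$ in $U_0(\A_\G)$ or $\aut_0\W_\G$, Fioravanti asked whether the complexity of $\Fix\varphi$ is bounded in terms of the number of vertices of $\G$ \cite[Question~5(2)]{Fio24}. The answer is positive, and one can allow any number of automorphisms.

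\begin{thmintro}\label{thmC}
For every $n$ there is a constant $C(n)$ such that, for every graph $\G$ with $n$ vertices:
\begin{enumerate}
\item if $\Phi\cu U(\A_\G)$ is any subset, then $\Fix\Phi$ has a classifying space with at most $C(n)$ cells;
\item if $\Phi\cu\aut_0\W_\G$ is any subset, then $\Fix\Phi$ is generated by at most $C(n)$ elements.
\end{enumerate}
\end{thmintro}

To our knowledge, no such bound was known even for a single automorphism. The closest earlier result is the decomposition of $\Fix\varphi$ as a finite graph of groups in \cite[Corollary~E]{Fio24}, which gives no control on the size of the graph.

Unlike for free groups, $C(n)$ must grow at least exponentially. Indeed, the commutator subgroup of $(\Z/2\Z)^{*k}$ is free of rank $(k-2)2^{k-1}+1$, and it is the fixed subgroup of an untwisted automorphism of a right-angled Artin group on $2k$ generators \cite[Corollary~B]{Fio23}. Untwistedness cannot be dropped, even among finitely generated fixed subgroups. If $\alpha\colon\F_2\to\Z^2$ is the abelianisation and $A\in{\rm SL}_2\Z$ has trace $t>2$, the automorphism $(g,v)\mapsto(g,Av+\alpha(g))$ of $\F_2\times\Z^2$ has a free fixed subgroup of rank $t-1$.

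Theorem~\ref{thmC} needs the following version of the Collins--Turner theorem for groups of automorphisms. The Kurosh rank $\kappa$ is recalled in Section~\ref{sec:free}.

\begin{propintro}\label{propD}
Let $G=G_1*\dots*G_k*\F_r$ with all $G_i\neq 1$. If a group $\Phi$ acts on $G$ by automorphisms that permute the conjugates of the $G_i$, then $\kappa(\Fix\Phi)\leq k+r$.
\end{propintro}

For $k=0$ this is the rank bound of \cite{BH92,DV96}, and for cyclic $\Phi$ see \cite{CT94,Syk06}. Our proof uses von Neumann dimension and no train tracks. It is related to the $L^2$--independence of subgroups studied in \cite{AJ22}, but we have not found it in the literature.

\subsection{On the proof of Theorem~\ref{thmA}}

The cubical proof in \cite{Fio24}, modelled on \cite{Coo87,Pau89}, uses that medians lie on geodesics. A general coarse median has no such property, and its errors accumulate under iteration. Instead, we move a point $w$ along a geodesic from $1$ to $h\in H$, and push ahead of it an element of $H$ lying coarsely between $w$ and $h$. Each push restores this betweenness with an error that does not depend on the previous one.

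\subsection{On the proof of Theorem~\ref{thmC}}

We view $\Fix\Phi$ as the centraliser in $G$ of a complement $S$ in $G\rtimes\Phi$, and we argue by induction on $n$.
\begin{enumerate}
\item We study \emph{marked subgroups} $QS$, where $Q$ is parabolic and normalised by $S$. For automorphisms in $U_0(\A_\G)$ or $\aut_0\W_\G$, two marked subgroups can intersect in only boundedly many ways (Theorem~\ref{intersections}). This is the main step.
\item It follows that, if $G\rtimes\Phi$ acts on a complex with parabolic $G$--stabilisers and few orbits of cells, then $\Fix\Phi$ has few orbits of $S$--fixed cells.
\item When $\G$ is connected and irreducible, such a complex is provided by the invariant tree of \cite[Proposition~D]{Fio24}. To allow graph automorphisms, we replace it with a variant of Guirardel's core \cite{Gui05} in a product of trees.
\end{enumerate}

\subsection{Further questions.}

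Our results fall short of the following. We do not know the true growth of $C(n)$; the proof gives a bound far above exponential. We do not know whether the groups in Theorem~\ref{thmC} fall into finitely many isomorphism types, or whether part~(2) holds for all of $\aut\W_\G$. Finally, \cite[Definition~2.24]{Fio24} allows the error in the equivariance condition to depend on $g$. Our proof of Theorem~\ref{thmA} needs it to be uniform over $g\in H$, so it does not cover that weaker notion.

\smallskip
{\bf Outline of the paper.} Section~\ref{sec:prelim} fixes notation. Theorem~\ref{thmA} and Corollary~\ref{corB} are proved in Section~\ref{sec:approx}, on which the later sections do not depend. Section~\ref{sec:free} proves Proposition~\ref{propD}, Section~\ref{sec:marked} studies marked subgroups, and Section~\ref{sec:bound} proves Theorem~\ref{thmC}.

\section{Preliminaries.}\label{sec:prelim}

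\subsection{Coarse medians.}

Let $d$ be a word metric on $G$, and write $|g|=d(1,g)$. A map $\mu\colon G^3\to G$ is a \emph{coarse median} \cite{Bow13} if the following hold.
\begin{enumerate}
\item[(C1)] There is $K$ with $d(\mu(a,b,c),\mu(a',b',c'))\leq K\,(d(a,a')+d(b,b')+d(c,c'))+K$.
\item[(C2)] For each finite $A\cu G$, there are a finite median algebra $\Pi$ and maps $\pi\colon A\to\Pi$ and $\lambda\colon\Pi\to G$ such that $\lambda$ preserves medians and $\lambda\pi$ is the inclusion, both up to an error depending only on $\#A$.
\end{enumerate}
The \emph{rank} is at most $\nu$ if $\Pi$ can always be taken of rank at most $\nu$. After a bounded perturbation, we assume that $\mu$ is symmetric and $\mu(a,a,b)=a$. By (C1) and (C2), each identity that is valid in all median algebras holds for $\mu$ up to a uniformly bounded error. A homomorphism is \emph{coarse-median preserving} if it commutes with the coarse medians up to bounded error.

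\subsection{Parabolic subgroups.}\label{sub:parabolic}

Let $\G$ be a simplicial graph with $n$ vertices, and let $G$ be $\A_\G$ or $\W_\G$. We identify full subgraphs with their vertex sets. The subgroup generated by $\Delta\cu\G$ is denoted $G_\Delta$, and its conjugates are the \emph{parabolic} subgroups of \emph{type} $\Delta$. Cosets of $G_\Delta$ are convex in the standard Cayley graph, which is the $1$--skeleton of a $\CAT$ cube complex. We call $\G$ \emph{irreducible} if it is not a nontrivial join.

Let $\Delta^\perp$ be the set of vertices adjacent to all vertices of $\Delta$. For $P=gG_\Delta g^{-1}$, set $P^\perp=gG_{\Delta^\perp}g^{-1}$. The following facts are standard; see \cite[Section~3]{AM15}.
\begin{enumerate}
\item[(P1)] The parabolic subgroups of $G$ contained in a parabolic $Q$ are the parabolic subgroups of $Q$. A proper inclusion of parabolics gives a proper inclusion of types.
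\item[(P2)] Intersections of parabolics are parabolic. By (P1), the intersection of a family of parabolics equals the intersection of any given member with at most $n$ others.
\item[(P3)] We have $N_G(P)=P\times P^\perp$. If $\G$ is irreducible and $1\neq P\neq G$, this is a proper subgroup.
\end{enumerate}
By (P1), if $P$ and $Q$ are parabolic, then $N_G(P)$ acts transitively on the set of $P$--fixed points in $G/Q$. In the Artin case, parabolic subgroups are closed under taking roots.

A \emph{visual splitting} is a decomposition $\G=\G_+\cup\G_-$ into proper subgraphs such that $\Lambda:=\G_+\cap\G_-$ is \emph{nonempty} and no edge joins $\G_+\setminus\Lambda$ to $\G_-\setminus\Lambda$. Let $T$ be the Bass--Serre tree of $G=G_{\G_+}*_{G_\Lambda}G_{\G_-}$. Since the $G_{\G_\pm}$ are self-normalising, vertices of $T$ can be identified with their stabilisers. An automorphism \emph{preserves} the splitting if, up to an inner automorphism, it preserves both $G_{\G_+}$ and $G_{\G_-}$. It then acts on $T$ without inversions.

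For a parabolic $Q\neq 1$, let $T_Q$ be its fixed subtree if $Q$ is elliptic, and its minimal subtree otherwise. In the latter case, if $Q=yG_\Delta y^{-1}$, then $\Delta$ meets both $\G_\pm\setminus\Lambda$ and the edges of $T_Q$ are the cosets of $G_\Lambda$ that meet $yG_\Delta$. In both cases, every vertex of $T_Q$ has nontrivial $Q$--stabiliser.

For an end $\xi$ of $T$, let $E_\xi\leq G$ consist of the elements fixing some ray to $\xi$ pointwise. By (P1) and (P2), this is a proper parabolic subgroup and it fixes a single such ray.

\begin{lem}\label{two edges}
For distinct edges $e,e'$ of $T$, there is an element $v\neq 1$ that centralises $G_e\cap G_{e'}$ and lies in every non-elliptic parabolic $Q$ with $e,e'\cu T_Q$.
\end{lem}
\begin{proof}
We can assume that $e=G_\Lambda$ and $e'=gG_\Lambda$, with $g$ shortest in $G_\Lambda gG_\Lambda$. Let $v$ be the first letter of a reduced word for $g$. By the normal form theorem, $G_\Lambda\cap gG_\Lambda g^{-1}$ is generated by the vertices of $\Lambda$ adjacent to all letters of $g$, so it commutes with $v$.

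The hyperplane dual to the edge $[1,v]$ of the Cayley graph separates the cosets $e$ and $e'$. If $Q=yG_\Delta y^{-1}$ is as in the statement, then $yG_\Delta$ meets both cosets. Hence it contains an edge $[h,hv]$ parallel to $[1,v]$, and $v=hvh^{-1}\in Q$.
\end{proof}

\begin{lem}\label{end}
Let a group $S$ act on a tree without inversions and without a fixed vertex. Then some end $\xi$ belongs to every $S$--invariant subtree and is fixed by every automorphism commuting with $S$.
\end{lem}
\begin{proof}
If $S$ has a loxodromic element, take its attracting end. Otherwise $S$ fixes a unique end \cite[I.6.5]{Ser80}. The same holds in each invariant subtree, so we can take this end.
\end{proof}

\subsection{Automorphisms of right-angled groups.}

For $G=\A_\G$, we call the elements of $U(\A_\G)$ \emph{admissible}, and those of $U_0(\A_\G)$ \emph{pure}. The latter group is generated by inversions, folds and partial conjugations. For $G=\W_\G$, both words refer to the elements of $\aut_0\W_\G$. Inner automorphisms are pure. Each admissible automorphism is the product of a graph automorphism and a pure one, and the pure ones form a normal subgroup of index at most $n!$.

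\begin{lem}\label{automorphisms}
\begin{enumerate}
\item[]
\item If an admissible (resp.\ pure) automorphism preserves a parabolic $P$, its restriction to $P$ is admissible (resp.\ pure).
\item A pure automorphism that preserves a parabolic $P$ also preserves $P^\perp$. If $\G=\G_1*\G_2$ is a join, pure automorphisms preserve each $G_{\G_i}$.
\item If $\Delta$ is a component of $\G$ with $G_\Delta\not\simeq\Z$, pure automorphisms preserve the conjugacy class of $G_\Delta$.
\item If $\G$ is connected and irreducible and $n\geq 2$, some visual splitting is preserved by all pure automorphisms.
\end{enumerate}
\end{lem}
\begin{proof}
In the Artin case, part~(1) follows from \cite[Proposition~A and Lemma~3.29]{Fio24}. In the Coxeter case it follows from (P1), as pure automorphisms are exactly those taking each generator to a conjugate \cite{Muh98}. Pure automorphisms preserve the conjugacy class of each $G_{\Delta^\perp}$ \cite[Lemma~4.30]{Fio24}. This gives part~(2), since $P^\perp$ is the only parabolic of its type in $N_G(P)$. Part~(3) is checked on generators. Part~(4) is \cite[Lemma~5.3 and Proposition~5.5]{Fio24}. The results quoted for parts~(2) and~(4) are proved there for both kinds of groups.
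\end{proof}

\section{Approximate subalgebras of coarse median groups.}\label{sec:approx}

Let $\mu$ be a coarse median on $G$. Write $[a,b]_r$ for the set of $x\in G$ with $d(x,\mu(a,b,x))\leq r$.

\begin{lem}\label{intervals}
\begin{enumerate}
\item[]
\item There is $r_0$ such that $\mu(a,b,c)\in[a,b]_{r_0}$ for all $a,b,c\in G$.
\item For every $r$ there is $r'$ such that, if $[w,h]_r\cap[k,k']_r\neq\emptyset$, then $\mu(k,k',h)\in[w,h]_{r'}$.
\end{enumerate}
\end{lem}
\begin{proof}
Every median algebra embeds in a power of $\{0,1\}$, where one checks the identities
\begin{gather*}
m(a,b,m(a,b,c))=m(a,b,c),\qquad m(y,h,m(x,h,w))=m(m(y,h,x),h,w),\\
m\big(m(k,k',h),h,m(k,k',x)\big)=m(k,k',h).
\end{gather*}
The first gives part~(1). For part~(2), let $x$ lie in the intersection and set $y=\mu(k,k',h)$. Write $\approx$ for equality up to an error bounded in terms of $r$ and $\mu$. The third identity gives $y\approx\mu(y,h,\mu(k,k',x))\approx\mu(y,h,x)$. The second then gives
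\[y\approx\mu(y,h,x)\approx\mu(y,h,\mu(x,h,w))\approx\mu(\mu(y,h,x),h,w)\approx\mu(y,h,w).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\mu(H\times H\times H)$ lie within distance $L$ of $H$, and let $E$ bound the equivariance error for elements of $H$. Thus $k[a,b]_r\cu[ka,kb]_{r+E}$ for $k\in H$. Let $r'$ be given by Lemma~\ref{intervals}(2) for $r=r_0+2E$, and set $R=r'+(K+1)L+K$. By (C1), every point within $L$ of $[w,h]_{r'}$ lies in $[w,h]_R$.

Call $y\in G$ \emph{visible} if $|y|\leq R+2K$ and $y\in[1,h_y]_{r_0+E}$ for some $h_y\in H$. There are finitely many visible elements. Fix one $h_y$ for each, and let $D$ bound their lengths.

\smallskip
{\bf Claim:} \emph{if $h,k\in H$, $k\in[w,h]_R$ and $d(w,w')\leq 1$, then there is $\bar k\in H\cap[w',h]_R$ with $d(k,\bar k)\leq KD+K+L$.}

\smallskip\noindent
\emph{Proof of Claim.}
Set $x=\mu(w',h,k)$. Then $d(x,k)\leq R+2K$, and $x$ lies in both $[k,h]_{r_0}$ and $[w',h]_{r_0}$. Hence $y=k^{-1}x$ lies in $[1,k^{-1}h]_{r_0+E}$, so it is visible. Setting $k'=kh_y\in H$, we get $x\in[k,k']_{r_0+2E}$.

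By Lemma~\ref{intervals}(2), the point $z=\mu(k,k',h)$ lies in $[w',h]_{r'}$. Comparing with $\mu(k,k,h)=k$ gives $d(z,k)\leq KD+K$. We can take $\bar k\in H$ within distance $L$ of $z$.
\hfill$\blacksquare$

\smallskip
Given $h\in H$, choose a geodesic $1=w_0,\dots,w_\ell=h$ in $G$. Starting from $k_0=1$, the Claim produces elements $k_i\in H\cap[w_i,h]_R$ with $d(k_i,k_{i+1})\leq KD+K+L$. Since $k_\ell\in[h,h]_R$, we have $d(k_\ell,h)\leq R$. So $h$ is a product of $|h|+1$ elements from a fixed finite subset of $H$. This proves part~(1).

For part~(2), compose $\mu$ with a nearest-point projection to $H$. By part~(1), we can work with the restriction of $d$ to $H$, so (C1) and equivariance are clear. In (C2), for $A\cu H$, replace $\Pi$ with the subalgebra generated by $\pi(A)$. Its size is bounded in terms of $\#A$, so its image under $\lambda$ is uniformly close to $H$ and can be projected to $H$. The last assertion now follows from \cite[Section~8]{Bow13}.
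\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
Let $H$ be the intersection of the equalisers of the pairs $\alpha_i,\beta_i$. The fibres of the map $g\mapsto(\alpha_i(g)^{-1}\beta_i(g))_i$ are the cosets $Hg$. For $x,y,z\in H$, the elements $\alpha_i\mu(x,y,z)$ and $\beta_i\mu(x,y,z)$ are uniformly close. Thus $\mu(H\times H\times H)$ lies in finitely many cosets $Hg$, and Theorem~\ref{thmA} applies.
\end{proof}

\section{Fixed subgroups in free products.}\label{sec:free}

Let $G=G_1*\dots*G_k*\F_r$. Every subgroup $H$ is the free product of a free group and of its nontrivial intersections with conjugates of the $G_i$, one from each $H$--conjugacy class. The \emph{Kurosh rank} $\kappa(H)$ is the number of these intersections plus the rank of the free group. Suppose that $H$ acts cocompactly on a tree, without inversions and freely on edges, and that these intersections are exactly the nontrivial vertex-stabilisers. Then
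\begin{equation}\label{kurosh}
\kappa(H)-1=\#\{\text{orbits of edges}\}-\#\{\text{orbits of vertices with trivial stabiliser}\}.
\end{equation}

We use the Almost Stability Theorem \cite[Theorem~III.8.5]{DD89}: if a group $\Pi$ acts on a set $E$ with finite stabilisers, then every $\Pi$--invariant almost-equality class of functions $E\to\{0,1\}$ is the vertex set of a $\Pi$--tree with finite edge-stabilisers. The following consequence is a form of Nielsen realisation for free products.

\begin{lem}\label{realisation}
Let $Z=Z_1*\dots*Z_j*\F_q$ with all $Z_i\neq 1$. Let a finite group $F$ act on $Z$, permuting the conjugates of the $Z_i$. Then $Z\rtimes F$ acts without inversions on a tree $Y$ such that $Z$ acts freely on edges, with at most $6(j+q)$ orbits, and the nontrivial vertex-stabilisers in $Z$ are the conjugates of the $Z_i$.
\end{lem}
\begin{proof}
If $Z$ is trivial or equal to $Z_1$, take a point. If $Z=\F_1$, take a line with two orbits of edges. Otherwise, set $\Pi=Z\rtimes F$ and let $Y_0$ be a Bass--Serre tree of the given splitting, with edges oriented invariantly. The group $\Pi$ acts freely on the edge set $E$ of the forest $\Pi\times_ZY_0$. A choice of one vertex in each of the $\#F$ components defines a function $E\to\{0,1\}$, recording which edges point towards the chosen vertices. These functions form a $\Pi$--invariant set and any two are almost equal. Let $Y$ be a $\Pi$--tree whose vertex set is their almost-equality class.

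Each $Z_i$ fixes a vertex in every component of the forest, hence a vertex of $Y$. Conversely, the $Z$--stabiliser of a vertex of $Y$ has bounded orbits in $Y_0$, so it is trivial or conjugate into some $Z_i$. Collapse all edges of $Y$ with nontrivial $Z$--stabiliser. By malnormality, the resulting tree has the required stabilisers.

Pass to the minimal $Z$--invariant subtree, which is cocompact and $\Pi$--invariant, and erase the vertices of valence $2$ with trivial $Z$--stabiliser. The remaining vertices with trivial stabiliser have valence at least $3$, so \eqref{kurosh} bounds the number of orbits of edges by $3(j+q)$. Finally, subdivide once.
\end{proof}

\begin{lem}\label{periodic}
In the setting of Proposition~\ref{propD}, let $P\leq G$ be the subgroup of elements with finite $\Phi$--orbit. Then $\kappa(P)\leq k+r$.
\end{lem}
\begin{proof}
Adding a factor $G_{k+1}=\Z$ fixed by $\Phi$ increases both sides by $1$, so we can assume that $P$ contains one of the $G_i$. Let $V$ be the set of conjugates of the $G_i$, and let $V_P\neq\emptyset$ be the set of those meeting $P$ nontrivially. Every element of $V_P$ has finite $\Phi$--orbit. Let $I$ and $I_P$ be the kernels of the augmentations $\C V\to\C$ and $\C V_P\to\C$.

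The set $V$ is the vertex set of a $G$--tree with $b=k+r-1$ free orbits of edges. Hence $I$ is a free $\C G$--module of rank $b$. Likewise, $I_P$ is a free $\C P$--module of rank $\kappa(P)-1$. The quotient $I/I_P\simeq\C[V\setminus V_P]$ is a free $\C P$--module, so $I_P$ is a direct summand of $I$ over $\C P$.

Let $\xi_1,\dots,\xi_a$ be part of a basis of $I_P$. We need to show that $a\leq b$. Let $J$ be the $a\times b$ matrix over $\C G$ expressing the $\xi_i$ in a basis of $I$, and set
\[W=\{w\in\ell^2(G)^a\mid wJ=0\}.\]
Let $e_1,\dots,e_a$ be the standard basis of $\C G^a\cu\ell^2(G)^a$.

\smallskip
{\bf Claim:} \emph{we have $W\cap\ell^2(P)^a=0$.}

\smallskip\noindent
\emph{Proof of Claim.}
There is a $\C P$--linear map $\rho\colon I\simeq\C G^b\to\C P^a$ with $\rho(\xi_i)=e_i$. The entries of $J$ are supported on a finite union $\Omega$ of cosets $Pg$. The restriction of $\rho$ to $(\C\Omega)^b$ is given by a finite matrix over $\C P$, so it extends to a bounded operator $\ell^2(\Omega)^b\to\ell^2(P)^a$. By continuity, this is a left inverse of $w\mapsto wJ$ on $\ell^2(P)^a$.
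\hfill$\blacksquare$

\smallskip
Let $\Phi_0\leq\Phi$ be a finite-index subgroup fixing all $\xi_i$. Each $\varphi\in\Phi_0$ acts semilinearly on $I$, so $J=\varphi(J)A_\varphi$ for some matrix $A_\varphi$ over $\C G$. If $wJ=0$, then $\varphi(w)J=\varphi(wJ)A_\varphi=0$. Thus $W$ is invariant under the unitary action of $\Phi_0$ on $\ell^2(G)^a$, and the orthogonal projection $p$ onto $W$ commutes with this action.

It follows that each $p(e_i)$ is fixed by $\Phi_0$. A square-summable function that is constant on an infinite orbit vanishes there, so $p(e_i)$ is supported on $P$. By the Claim, $p(e_i)=0$. Since $p$ is $G$--equivariant, we get $W=0$. Hence $J$ gives a $G$--equivariant bounded injection $\ell^2(G)^a\to\ell^2(G)^b$. Comparing von Neumann dimensions \cite[Chapter~1]{Luc02} yields $a\leq b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propD}]
By Lemma~\ref{periodic}, the Kurosh decomposition of $P$ is $P_1*\dots*P_j*\F_q$ with $j+q\leq k+r$. Choose a finite-index normal subgroup $\Phi_0\lhd\Phi$ fixing $\F_q$ and a nontrivial element of each $P_i$. Then $\Phi_0$ preserves each $P_i$. So $Z=\Fix\Phi_0$ equals $Z_1*\dots*Z_j*\F_q$, with $1\neq Z_i\leq P_i$, and $\kappa(Z)=j+q$.

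Let $Y$ be the tree of Lemma~\ref{realisation} for the action of $F=\Phi/\Phi_0$ on $Z$. The group $H=\Fix\Phi$ acts on the nonempty subtree $Y^F$, and every nontrivial intersection of $H$ with a conjugate of some $G_i$ fixes a vertex of $Y^F$. If $z\in Z$ maps an $F$--fixed cell with trivial $Z$--stabiliser to an $F$--fixed cell, then $z\in H$. Thus the map $H\backslash Y^F\to Z\backslash Y$ is injective on edges and on vertices with trivial $Z$--stabiliser.

The image of this map is a nonempty subgraph of a finite connected graph, so it omits at least as many edges as vertices. Now \eqref{kurosh} gives $\kappa(H)\leq\kappa(Z)$.
\end{proof}

\section{Marked subgroups.}\label{sec:marked}

From now on, $G$ is $\A_\G$ or $\W_\G$, and $\G$ has $n$ vertices.

\subsection{Sections and flags.}

\begin{defn}
An \emph{extension} of $G$ is a group $M=G\rtimes\Phi$, where $\Phi$ is any group acting on $G$ by admissible automorphisms. It is \emph{pure} if these automorphisms are pure.
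\begin{enumerate}
\item A \emph{section} is a subgroup $S\leq M$ that projects isomorphically onto $\Phi$.
\item A \emph{marked subgroup} is a subgroup $N=QS$, where $Q$ is parabolic and $S$ is a section normalising $Q$. Its \emph{base} is $Q=N\cap G$.
\item A \emph{flag} is a pair $(N,J)$ of marked subgroups with $J\leq N$.
\end{enumerate}
\end{defn}

By Lemma~\ref{automorphisms}(1), a marked subgroup is an extension of its base, and it is pure if $M$ is. Marked subgroups that contain a common section intersect in a marked subgroup. If a parabolic $P$ is normalised by a section, then $N_M(P)$ is marked, and its conjugacy class depends only on the type of $P$. For marked subgroups and flags, conjugacy by $G$ and by $M$ are the same. An element of $G$ that normalises a section centralises it.

\begin{lem}\label{flags}
Let $M$ be pure and let $N$ be marked, with base $Q$. Then $N_G(N)=Q\cdot Z_G(N)$. Consequently:
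\begin{enumerate}
\item flags $(N,J)$ and $(N,J')$ are conjugate if and only if $J$ and $J'$ are conjugate under $Q$;
\item the conjugacy classes of flags $(N,J)$ and $(J,I)$ determine that of $(N,I)$.
\end{enumerate}
\end{lem}
\begin{proof}
An element of $N_G(N)$ normalises $Q$, so it is $qz$ with $q\in Q$ and $z\in Q^\perp\cap N_G(N)$. For $s\in N$, the commutator $[z,s]$ lies in $N\cap G=Q$. It also lies in $Q^\perp$, by Lemma~\ref{automorphisms}(2). Hence $z$ centralises $N$. Part~(1) follows. For part~(2), apply part~(1) to $J$ and note that the base of $J$ is contained in $N$.
\end{proof}

The next lemma handles free products. The device of adding free generators to compare several representatives of an outer automorphism goes back to \cite{BH92}.

\begin{lem}\label{two factors}
Let $G=B_1*\dots*B_j*\F_r$, with all $B_i\neq 1$ and $j+r\leq n$. Suppose that an extension $M$ permutes the set $\mc B$ of conjugates of the $B_i$. Consider the pairs $(B,S)$, where $S$ is a section normalising $B\in\mc B$ and at least one other member of $\mc B$. They form at most $2n$ conjugacy classes.
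\end{lem}
\begin{proof}
Let $S_1,\dots,S_m$ be pairwise non-conjugate sections, each normalising at least two members of $\mc B$. Let $k_i$ be the number of $Z_G(S_i)$--orbits of members of $\mc B$ normalised by $S_i$. We need to show that $\sum k_i\leq 2n$.

Form $\widehat G$ by adjoining to $G$ generators $z_B$ for $B\in\mc B$, with relations $gz_Bg^{-1}=z_{gBg^{-1}}$ for $g\in G$. Thus $\widehat G=(B_1\times\Z)*\dots*(B_j\times\Z)*\F_r$. The action of $\Phi$ extends to $\widehat G$ by permuting the $z_B$, and $\widehat G\rtimes\Phi$ retracts onto $M$. The group $H_i=Z_{\widehat G}(S_i)$ contains $z_B$ whenever $S_i$ normalises $B$. Using the retraction, we see that $\kappa(H_i)\geq k_i$. As $H_i$ meets two distinct conjugates of the factors, we also have $\kappa(H_i)\geq 2$.

For $s\in S_1$, let $x_i(s)\in G$ be the element with $x_i(s)s\in S_i$. Extend the conjugation action of $S_1$ on $\widehat G$ to $\widetilde G=\widehat G*\langle y_2\rangle*\dots*\langle y_m\rangle$ by $s(y_i)=y_ix_i(s)$, and set $y_1=1$. Let $H\leq\widetilde G$ be the fixed subgroup of this action.

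The group $S_1$ acts on the Bass--Serre tree of $\widetilde G$ with vertex set $\widetilde G/\widehat G$ and trivial edge groups. Its fixed edges are precisely the $H$--translates of the $m-1$ edges joining $\widehat G$ to the $y_i\widehat G$. The $H$--stabiliser of $y_i\widehat G$ is $y_iH_iy_i^{-1}$. These vertices lie in distinct $H$--orbits: if $y_lgy_i^{-1}\in H$ with $g\in\widehat G$, then $g$ conjugates $S_i$ to $S_l$, and the retraction gives $i=l$.

Therefore $H$ is the free product of the groups $y_iH_iy_i^{-1}$, and Proposition~\ref{propD} yields
\[\sum_i\max\{k_i,2\}\leq\kappa(H)\leq n+m-1.\]
This gives $m\leq n-1$, and then $\sum k_i\leq 2n$.
\end{proof}

\subsection{Intersections of marked subgroups.}

\begin{thm}\label{intersections}
For every $n$ there is a constant $b(n)$ with the following property. Let $M$ be a pure extension of $G$, and let $\mc N_1,\mc N_2$ be conjugacy classes of marked subgroups. As $N_1\in\mc N_1$ and $N_2\in\mc N_2$ range over the pairs containing a common section, the flags $(N_1,N_1\cap N_2)$ fall into at most $b(n)$ conjugacy classes.
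\end{thm}
\begin{proof}
We argue by induction, with $b(0)=1$ and $b$ non-decreasing. A family of marked subgroups, or of flags, is \emph{bounded} if it meets a number of conjugacy classes that is bounded in terms of $n$ and $b(n-1)$. We say for short that a flag is bounded if it ranges over such a family as the data vary. Lemma~\ref{flags} and the inductive hypothesis, applied to $K$, give two rules.
\begin{enumerate}
\item[(R1)] If $(N,J)$ and $(J,I)$ are bounded, so is $(N,I)$.
\item[(R2)] If $(K,J)$ and $(K,J')$ are bounded, the base of $K$ is proper, and $J,J'$ contain a common section, then $(J,J\cap J')$ is bounded.
\end{enumerate}

Suppose first that $\G$ is a join, giving $G=G'\times G''$. Both factors are normal in $M$. A marked subgroup of $M$ is the fibre product over $\Phi$ of its images in $M/G''$ and $M/G'$. Intersections and conjugations are computed factorwise, so we obtain the bound $b(n-1)^2$.

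From now on $\G$ is irreducible. Let $Q_i$ be the base of $N_i$, and let $S\leq N_1\cap N_2$ be a section.

\smallskip
{\bf Step~1:} \emph{the flags with $Q_1\cap Q_2\neq 1$ are bounded.}

\smallskip\noindent
At the cost of a factor $2^n$, we can fix $P=Q_1\cap Q_2$. The members of $\mc N_i$ containing $P$ form a single $N_G(P)$--orbit (Subsection~\ref{sub:parabolic}), so we can also fix $N_1$. The quotient $\overline M=N_M(P)/P$ is a pure extension of $P^\perp$, which has fewer than $n$ generators. Each $\overline N_i=(N_i\cap N_M(P))/P$ is marked in $\overline M$, and $\overline N_2$ ranges over one conjugacy class. By induction and Lemma~\ref{flags}(1), there are at most $b(n-1)$ possibilities for $\overline N_1\cap\overline N_2$ up to conjugacy in $\overline N_1$. Its preimage in $N_M(P)$ is $N_1\cap N_2$, so Step~1 follows.

\smallskip
Step~1 holds for all pairs of conjugacy classes. Together with (P2) and (R1), it gives a third rule.
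\begin{enumerate}
\item[(R3)] Let $J$ be the intersection of any number of marked subgroups from a bounded family, all containing $S$, and let $K$ be one of them. If $J$ has nontrivial base, then $(K,J)$ is bounded.
\end{enumerate}

In Steps~2--4, we assume that $Q_1,Q_2\neq 1$ and $Q_1\cap Q_2=1$. Thus both $Q_i$ are proper and $N_1\cap N_2=S$. Call $N_1$ and $N_2$ \emph{linked} if there is a sequence $N_1=K_0,K_1,\dots,K_t=N_2$ of marked subgroups containing $S$ such that:
\begin{itemize}
\item all bases are proper, and consecutive bases intersect nontrivially;
\item $K_1,\dots,K_{t-1}$ are normalisers in $M$ of parabolic subgroups.
\end{itemize}
No bound on $t$ is required.

\smallskip
{\bf Step~2:} \emph{the flags $(N_1,S)$ arising from linked pairs are bounded.}

\smallskip\noindent
The $K_i$ belong to a bounded family. Let $i$ be the largest index such that $J=K_0\cap\dots\cap K_i$ has nontrivial base. Then $i<t$ and $J\cap K_{i+1}=S$. By (R3), the flags $(N_1,J)$, $(K_i,J)$ and $(K_i,K_i\cap K_{i+1})$ are bounded. By (R2), applied in $K_i$, the flag $(J,S)$ is bounded. We conclude by (R1).

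\smallskip
{\bf Step~3:} \emph{if $M$ preserves a visual splitting, then $N_1$ and $N_2$ are linked.}

\smallskip\noindent
Let $T$ be its tree. The subtrees $T_{Q_1}$ and $T_{Q_2}$ are $S$--invariant. If $S$ fixes a vertex of $T$, it fixes a vertex of each $T_{Q_i}$ and the path joining them. These two vertices have nontrivial stabilisers in $Q_1$ and $Q_2$, respectively, and edge groups are nontrivial. So the $M$--stabilisers of the vertices on the path link $N_1$ to $N_2$.

Otherwise, let $\xi$ be the end given by Lemma~\ref{end}, and let $E=\bigcap_{s\in S}sE_\xi s^{-1}$. This is a proper parabolic normalised by $S$. Choose two edges far enough towards $\xi$ that they lie in $T_{Q_1}\cap T_{Q_2}$ and are fixed by $E_\xi$. Let $v$ be the element that Lemma~\ref{two edges} assigns to them; it centralises $E$.

If $Q_i$ is elliptic, then $Q_i\leq E_\xi$, hence $Q_i\leq E$. If not, then $v\in Q_i$. Since $Q_1\cap Q_2=1$, one of the $Q_i$ is elliptic, so $E\neq 1$. Thus $N_G(E)$ is proper by (P3), and it meets both $Q_i$ nontrivially. The sequence $N_1,N_M(E),N_2$ is as required.

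\smallskip
{\bf Step~4:} \emph{if $M$ preserves no visual splitting, the flags $(N_1,S)$ are bounded.}

\smallskip\noindent
By Lemma~\ref{automorphisms}(4), the graph $\G$ is disconnected. Let $\mc D$ be the set of proper nonempty subgraphs $\Delta$ such that $M$ preserves the conjugacy class of $G_\Delta$. It contains the types of the $Q_i$, and all components $\Delta$ with $G_\Delta\not\simeq\Z$.

\smallskip
{\bf Claim:} \emph{if $\Delta\in\mc D$ is maximal and $\Delta'\in\mc D$ is a union of components meeting $\Delta$, then $\Delta'\cu\Delta$.}

\smallskip\noindent
\emph{Proof of Claim.}
Let $\varphi$ be an automorphism induced by $M$. After composing with an inner automorphism, it preserves $G_\Delta$. Then $\varphi(G_{\Delta\cap\Delta'})=G_\Delta\cap\varphi(G_{\Delta'})$ is a parabolic whose type is contained in $\Delta\cap\Delta'$. Comparing abelianisations, the type equals $\Delta\cap\Delta'$. After a further conjugation by an element of $G_\Delta$, the map $\varphi$ also preserves $G_{\Delta\cap\Delta'}$. Since the free factor $G_{\Delta'}$ is malnormal, $\varphi$ now preserves $G_{\Delta'}$ as well.

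If $\Delta'\not\cu\Delta$, maximality gives $\Delta\cup\Delta'=\G$. This is a visual splitting preserved by $M$, a contradiction.
\hfill$\blacksquare$

\smallskip
By the Claim, the maximal elements $\Delta_1,\dots,\Delta_j$ of $\mc D$ are unions of components. By the Claim again, they are disjoint. So $G=G_{\Delta_1}*\dots*G_{\Delta_j}*\F_r$ with $j+r\leq n$. Each $Q_i$ lies in a unique conjugate $B_i$ of one of these $j$ factors, and $N_i\leq N_M(B_i)$.

If $B_1=B_2$, then $N_M(B_1)$ links $N_1$ to $N_2$ and Step~2 applies. Otherwise, the flag $(N_M(B_1),S)$ is bounded by Lemma~\ref{two factors}. The flag $(N_M(B_1),N_1)$ is determined by $N_1$, so it is bounded too. Now (R2) shows that $(N_1,S)$ is bounded.

\smallskip
{\bf Step~5:} \emph{the case of a trivial base.}

\smallskip\noindent
Steps~1--4 prove the theorem for all pairs of classes with nontrivial bases. If $Q_1=1$, the only flag is $(N_1,N_1)$. If $Q_2=1$, we can fix $N_2=S$. Let $I$ be the intersection of all members of $\mc N_1$ containing $S$. By (P2), we reach $I$ from any such member $N_1$ in at most $n$ steps, each intersecting two marked subgroups with nontrivial bases. So $(N_1,I)$ is bounded by (R1). Composing with the single flag $(I,S)$ completes the proof.
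\end{proof}

\begin{cor}\label{orbits}
Let $M$ be a pure extension, $N$ a marked subgroup and $S$ a section. Then $Z_G(S)$ has at most $b(n)$ orbits on the set of $S$--fixed points in $M/N$.
\end{cor}
\begin{proof}
Each fixed point $gN$, with $g\in G$, gives a flag $(gNg^{-1},S)$. By Theorem~\ref{intersections}, these fall into at most $b(n)$ classes. Suppose that $h\in G$ conjugates the flag of $gN$ to that of $g'N$. Then $h\in Z_G(S)$, and Lemma~\ref{flags} gives $hgN=g'zN$ with $z\in Z_G(N)$. Since $g'zg'^{-1}$ centralises $S$, the two points lie in the same orbit.
\end{proof}

\section{The uniform bound.}\label{sec:bound}

\subsection{An invariant cube complex.}\label{sub:core}

In this subsection, $\G$ is connected and irreducible, $n\geq 2$, and $M$ is any extension of $G$. Let $T_1$ be the tree of a visual splitting as in Lemma~\ref{automorphisms}(4). The images of this splitting under graph automorphisms are also preserved by all pure automorphisms, and $M$ permutes their trees. Let $T_1,\dots,T_l$ be the $M$--orbit of $T_1$, so that $l\leq n!$ and $M$ acts on $\mathbf T=T_1\times\dots\times T_l$.

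\begin{lem}\label{core}
The group $M$ acts on a finite-dimensional $\CAT$ cube complex $\mc K$ such that:
\begin{enumerate}
\item the number of $G$--orbits of cubes is bounded in terms of $n$;
\item the $G$--stabiliser of each cube is a proper parabolic subgroup, and it fixes the cube pointwise;
\item every subgroup of $M$ with bounded orbits in $\mathbf T$ has bounded orbits in $\mc K$.
\end{enumerate}
\end{lem}
\begin{proof}
If $l=1$, take $\mc K=T_1$. So we can assume that $G=\A_\G$. A \emph{halfspace} of $\mathbf T$ is the preimage of one side of an edge of some $T_i$. Following \cite{Gui05}, call a pair of halfspaces $\mf h,\mf k$ \emph{heavy} if there is $g\in G$, loxodromic in every $T_i$, such that $g^po\in\mf h\cap\mf k$ for all large $p$. This does not depend on the vertex $o\in\mathbf T$. Let $V$ be the set of vertices $x\in\mathbf T$ such that any two halfspaces containing $x$ form a heavy pair.

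\smallskip
{\bf Claim~1:} \emph{$V$ is a nonempty, $M$--invariant median subalgebra.}

\smallskip\noindent
\emph{Proof of Claim~1.}
Invariance is clear. If two halfspaces contain the median of three points, then they both contain one of the three points. So $V$ is a subalgebra.

The product $g$ of all standard generators is loxodromic in every $T_i$. Edge groups have infinite index in vertex groups, so stabilisers of ends have infinite index in $G$. By B.~H.~Neumann's lemma, finitely many cosets of such subgroups cannot cover $G$. Hence there is $h\in G$ such that $g$, $g^{-1}$ and $hgh^{-1}$ have three distinct attracting ends in every $T_i$. Let $x_i$ be the centre of these ends. Each halfspace containing $x=(x_i)$ contains two of the three ends in the relevant tree, so $x\in V$.
\hfill$\blacksquare$

\smallskip
Intervals in $V$ are finite, so $V$ is the vertex set of a $\CAT$ cube complex $\mc K$ \cite{Che00,Rol98}. Two vertices are adjacent when no third point of $V$ lies between them. Every wall of $V$ comes from $\mathbf T$, which gives $\dim\mc K\leq l$ and part~(3). Vertex-stabilisers in $G$ are proper parabolics by (P2). As they are closed under roots, part~(2) follows.

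A vertex $u\in T_i$ is a coset of a subgroup $G_\Delta$, and so is an edge $e$. We write $X(u)$ and $X(e)$ when viewing them as convex subsets of the Cayley graph. For a halfspace $\mf h$ bounded by an edge $e$ of $T_i$, let $X(\mf h)$ be the union of the $X(u)$ over the vertices $u\in T_i$ on that side. This set is connected, and any path leaving it does so from a point of $X(e)$.

\smallskip
{\bf Claim~2:} \emph{if $u\in T_i$ and $u'\in T_j$ satisfy $d(X(u),X(u'))=D\geq 1$, there are halfspaces $\mf h\ni u$ of $T_i$ and $\mf k\ni u'$ of $T_j$ with $d(X(\mf h),X(\mf k))\geq D$. The pair $\mf h,\mf k$ is not heavy.}

\smallskip\noindent
\emph{Proof of Claim~2.}
Since $X(u')$ is connected and misses $X(u)$, the edges of $T_i$ whose cosets meet $X(u')$ form a subtree avoiding $u$. So there is an edge $e$ at $u$ whose side $\mf h\ni u$ satisfies $X(\mf h)\cap X(u')=\emptyset$. Choose $e'$ and $\mf k$ symmetrically.

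The connected set $X(\mf h)$ avoids $X(e')\cu X(u')$, and it contains $X(u)$, which misses $X(\mf k)$. So it is disjoint from $X(\mf k)$. A shortest path between these two sets runs from $X(e)\cu X(u)$ to $X(e')\cu X(u')$, which gives the inequality. Finally, let $o\in\mathbf T$ be a vertex all of whose cosets contain $1$. If $g^po\in\mf h\cap\mf k$, then $g^p\in X(\mf h)\cap X(\mf k)$, which is impossible.
\hfill$\blacksquare$

\smallskip
By Claim~2, for $x\in V$ the cosets $X(x_i)$ intersect pairwise. By Helly's lemma they have a common point. In particular, there is $o\in V$ all of whose cosets contain $1$.

Let $x,y\in V$ be adjacent, and suppose that $d(X(x_i),X(y_j))\geq 2$. Take $\mf h\ni x$ and $\mf k\ni y$ as in Claim~2. As this pair is not heavy, we have $x\notin\mf k$ and $y\notin\mf h$. Some $g\in G$ lies in neither $X(\mf h)$ nor $X(\mf k)$, so $go\notin\mf h\cup\mf k$. Then the median of $x,y,go$ lies in $V$, between $x$ and $y$, and outside $\mf h\cup\mf k$. This contradicts adjacency. Hence $d(X(x_i),X(y_j))\leq 1$ for all $i,j$.

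The same inequality holds for any two vertices $x,y$ of a cube of $\mc K$. Indeed, the projection of the cube to each tree factors through one coordinate, so there are equal or adjacent vertices $x',y'$ with $x'_i=x_i$ and $y'_j=y_j$. Apply Helly's lemma to the cubical neighbourhoods of all cosets occurring in the cube, which are convex and intersect pairwise. After a translation, all these cosets meet the ball of radius $n$ about $1$. This proves part~(1).
\end{proof}

\subsection{The induction.}

In the Artin case, let $c(H)$ be the least number of cells in a classifying space for a group $H$. In the Coxeter case, let $c(H)$ be one plus the least number of generators of $H$. In both cases, $c(H\times H')\leq c(H)c(H')$. Moreover, suppose that $H$ acts on a contractible simplicial complex, with each simplex fixed pointwise by its stabiliser. Then
\begin{equation}\label{borel}
c(H)\leq\sum_\sigma c(H_\sigma),
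\end{equation}
where $\sigma$ runs over representatives of the orbits of simplices. For classifying spaces, this is the Borel construction followed by rebuilding \cite[Section~6.1]{Geo08}. For generators, it follows from the action on the $1$--skeleton.

\begin{prop}\label{induction}
Let $M=G\rtimes\Phi$ be an extension. Let $\Phi_0\lhd\Phi$ have index at most $m$ and act by pure automorphisms. Let $S_0$ be a section of $M_0=G\rtimes\Phi_0$, set $Z=Z_G(S_0)$, and let $\mc S$ be the set of sections of $M$ containing $S_0$. Then the number of $Z$--conjugacy classes in $\mc S$, and the numbers $c(Z_G(S))$ for $S\in\mc S$, are bounded in terms of $n$ and $m$.
\end{prop}
\begin{proof}
We argue by induction on $n$; ``bounded'' will refer to $n$ and $m$. We can assume that $\mc S$ contains a section $S$. It normalises $S_0$ and $Z$, so $L=ZS$ is a group and $L/S_0\simeq Z\rtimes F$, where $F=S/S_0$ has order at most $m$. Corresponding elements of two members of $\mc S$ differ by an element of $G$ normalising $S_0$. So all members of $\mc S$ lie in $L$.

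If $Z$ is abelian with a bounded number of generators, the proposition holds: the classes in $\mc S$ correspond to $H^1(F;Z)$, which has bounded order, and each $Z_G(S)$ is a subgroup of $Z$. This covers $n\leq 1$. In most other cases, we use the following.

\smallskip
{\bf Claim:} \emph{it suffices to find an action of $L/S_0$ on a simplicial complex $Y$, with each simplex fixed pointwise by its stabiliser, such that:}
\begin{enumerate}
\item[(a)] \emph{the fixed set of each member of $\mc S$ is nonempty and contractible;}
\item[(b)] \emph{$Z$ has boundedly many orbits of simplices;}
\item[(c)] \emph{for each simplex $\sigma$, there is a proper parabolic $P_\sigma$, normalised by $L_\sigma$, with $Z_\sigma=Z\cap P_\sigma$.}
\end{enumerate}

\smallskip\noindent
\emph{Proof of Claim.}
Suppose that $S'\in\mc S$ fixes $\sigma$. Then $L_\sigma=Z_\sigma S'$, and the members of $\mc S$ fixing $\sigma$ are exactly the sections of the extension $P_\sigma S'$ that contain $S_0$. By (b) and the inductive hypothesis, the pairs $(S',\sigma)$ with $S'$ fixing $\sigma$ form boundedly many $Z$--orbits, and their stabilisers $Z_{P_\sigma}(S')$ have bounded complexity. By (a), this bounds the number of classes in $\mc S$. Applying \eqref{borel} to the action of $Z_G(S')$ on the fixed set of $S'$ bounds $c(Z_G(S'))$.
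\hfill$\blacksquare$

\smallskip
{\bf Case~1:} \emph{$\G$ is a join.}

\smallskip\noindent
The group $\Phi$ permutes the direct factors $G_1,\dots,G_k$ given by the irreducible join factors of $\G$, and $\Phi_0$ preserves each of them. If $\Phi$ is not transitive, then $G$ is the product of two proper parabolics normalised by $M$. In this case $\mc S$, $Z$ and the $Z_G(S)$ split as products, and we conclude by induction.

If $\Phi$ is transitive, let $\Phi_1$ be the stabiliser of $G_1$. Restricting a section to $\Phi_1$ and projecting to $G_1\rtimes\Phi_1$ induces a bijection on conjugacy classes of sections, and isomorphisms on their centralisers. This is the non-abelian Shapiro lemma. Members of $\mc S$ that are conjugate under $G$ are conjugate under $Z$, so we conclude by the inductive hypothesis for $G_1\rtimes\Phi_1$.

\smallskip
{\bf Case~2:} \emph{$\G$ is disconnected.}

\smallskip\noindent
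Write $G=G_1*\dots*G_k*\F_r$, where the $G_i$ are the groups of the components that are not isomorphic to $\Z$. Their conjugates are permuted by $M$. Proposition~\ref{propD} gives $\kappa(Z)\leq n$. Let $Y$ be the tree of Lemma~\ref{realisation}, for the Kurosh decomposition of $Z$ and the action of $F$. Conditions (a) and (b) are clear. For (c), take $P_\sigma=1$ if $Z_\sigma=1$. Otherwise, take the unique conjugate of a $G_i$ containing $Z_\sigma$.

\smallskip
In the remaining cases, $\G$ is connected and irreducible, and we use the notation of Subsection~\ref{sub:core}. The group $S_0$ acts on each $T_i$ without inversions. Since $S$ normalises $S_0$ and is transitive on the $T_i$, either $S_0$ fixes a vertex in all of these trees, or in none.

\smallskip
{\bf Case~3a:} \emph{$S_0$ fixes no vertex of $T_1$.}

\smallskip\noindent
By Lemma~\ref{end}, the group $Z$ fixes an end $\xi$ of $T_1$. Translation towards $\xi$ gives a homomorphism $\beta\colon Z\to\Z$ with kernel $Z\cap E_\xi$. Each $sE_\xi s^{-1}$ with $s\in S$ is the subgroup associated to an end of some $T_i$, and it is normalised by $Z$. So $P=\bigcap_{s\in S}sE_\xi s^{-1}$ is a proper parabolic normalised by $L$.

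If $P\neq 1$, then $L$ lies in the marked subgroup $N_M(P)$, whose base is proper, and we conclude by induction. If $P=1$, the homomorphisms $z\mapsto\beta(s^{-1}zs)$, for $s\in S/S_0$, embed $Z$ into $\Z^m$. This case was treated above.

\smallskip
{\bf Case~3b:} \emph{$S_0$ fixes a vertex of $\mathbf T$.}

\smallskip\noindent
Let $Y$ be the fixed subcomplex of $S_0$ in the barycentric subdivision of the complex $\mc K$ from Lemma~\ref{core}. Each member of $\mc S$ contains $S_0$ with finite index, so it has bounded orbits in $\mc K$. Its fixed set is therefore nonempty and convex for the $\CAT$ metric, which gives (a). Condition~(c) holds with $P_\sigma=G_\sigma$.

There are boundedly many $G$--orbits of simplices in the subdivision. The orbit of a simplex $\sigma\cu Y$ is $M_0/N$, where $N=G_\sigma S_0$ is marked in the pure extension $M_0$. By Corollary~\ref{orbits}, it contains at most $b(n)$ orbits of simplices of $Y$ under $Z$. This gives (b) and completes the proof.
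\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
We can assume that $\Phi$ is a subgroup. Let $\Phi_0$ be the subgroup of its pure elements, which is normal of index at most $n!$. In $M=G\rtimes\Phi$, the section $\Phi$ contains $\Phi_0$ and satisfies $Z_G(\Phi)=\Fix\Phi$. Proposition~\ref{induction}, with $S_0=\Phi_0$ and $m=n!$, bounds $c(\Fix\Phi)$ in terms of $n$.
\end{proof}

\begin{thebibliography}{Muh98}

\bibitem[AJ22]{AJ22} Y.~Antol\'in and A.~Jaikin-Zapirain, \emph{The Hanna Neumann conjecture for surface groups}, Compos. Math. 158 (2022).

\bibitem[AM15]{AM15} Y.~Antol\'in and A.~Minasyan, \emph{Tits alternatives for graph products}, J. Reine Angew. Math. 704 (2015).

\bibitem[BH92]{BH92} M.~Bestvina and M.~Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992).

\bibitem[Bow13]{Bow13} B.~H.~Bowditch, \emph{Coarse median spaces and groups}, Pacific J. Math. 261 (2013).

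\bibitem[Che00]{Che00} V.~Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000).

\bibitem[Coo87]{Coo87} D.~Cooper, \emph{Automorphisms of free groups have finitely generated fixed point sets}, J. Algebra 111 (1987).

\bibitem[CT94]{CT94} D.~J.~Collins and E.~C.~Turner, \emph{Efficient representatives for automorphisms of free products}, Michigan Math. J. 41 (1994).

\bibitem[DD89]{DD89} W.~Dicks and M.~J.~Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

\bibitem[DV96]{DV96} W.~Dicks and E.~Ventura, \emph{The group fixed by a family of injective endomorphisms of a free group}, Contemp. Math. 195, Amer. Math. Soc., 1996.

\bibitem[Fio23]{Fio23} E.~Fioravanti, \emph{Divisible cube complexes and finite-order automorphisms of RAAGs}, arXiv:2311.12680.

\bibitem[Fio24]{Fio24} E.~Fioravanti, \emph{Coarse-median preserving automorphisms}, Geom. Topol. 28 (2024); arXiv:2101.04415.

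\bibitem[Geo08]{Geo08} R.~Geoghegan, \emph{Topological methods in group theory}, Springer, 2008.

\bibitem[Ger87]{Ger87} S.~M.~Gersten, \emph{Fixed points of automorphisms of free groups}, Adv. Math. 64 (1987).

\bibitem[GL15]{GL15} V.~Guirardel and G.~Levitt, \emph{McCool groups of toral relatively hyperbolic groups and stabilizers of automorphisms}, Algebr. Geom. Topol. 15 (2015).

\bibitem[Gui05]{Gui05} V.~Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[M\"uh98]{Muh98} B.~M\"uhlherr, \emph{Automorphisms of graph-universal Coxeter groups}, J. Algebra 200 (1998).

\bibitem[Neu92]{Neu92} W.~D.~Neumann, \emph{The fixed group of an automorphism of a word hyperbolic group is rational}, Invent. Math. 110 (1992).

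\bibitem[Pau89]{Pau89} F.~Paulin, \emph{Points fixes des automorphismes de groupe hyperbolique}, Ann. Inst. Fourier 39 (1989).

\bibitem[Rol98]{Rol98} M.~A.~Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Universit\"at Regensburg, 1998.

\bibitem[Ser80]{Ser80} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem[Syk06]{Syk06} M.~Sykiotis, \emph{Fixed subgroups of endomorphisms of free products}, arXiv:math/0606159.

\end{thebibliography}

\end{document}
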